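# Strongly rational vertex operator algebras are rigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the deformation rigidity conjecture: a rational, $C_2$-cofinite vertex operator algebra of CFT type has no nontrivial graded deformations. It follows that every such algebra is defined over a number field, and that there are only countably many of them.

## 1. Introduction

Throughout, $V$ is a rational, $C_2$-cofinite vertex operator algebra of CFT type over $\mathbb C$. Such an algebra is called *strongly rational* if it is also self-dual. We do not need self-duality.

A *first-order deformation* of $V$ is a graded vertex algebra structure $Y+\epsilon Y_1$ on $E=V\oplus\epsilon V$ over $\mathbb C[\epsilon]/(\epsilon^2)$, with the same grading and vacuum as $V$. These deformations are classified by Huang's cohomology group $H^2_{1/2}(V,V)$ [Hu]. The *deformation rigidity conjecture* asserts that they are all trivial when $V$ is strongly rational. Linshaw and Qi [LQ] state the conjecture and trace it to Huang's problems on the moduli of conformal field theories.

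**Previous results.** To my knowledge, the conjecture has been proved only for explicit families.

- Linshaw and Qi [LQ] proved it for simple affine algebras at positive integral level, building on Kovalchuk and Qi [KQ].
- Butson and Nair [BN] proved it for the $(2,2n+1)$ Virasoro minimal models. The formal library [Lean] reports it for all Virasoro minimal models.

The closest general theorem is one cohomological degree lower: Han [Han] proved that every derivation of $V$ is inner, as conjectured by Dong and Griess.

**New results.** We prove the conjecture in general.

**Theorem A.** *For every first-order deformation of $V$ there is a weight-preserving linear map $\sigma:V\to V$ with $\sigma\mathbf 1=0$ and*
$$Y_1(a,x)b=\sigma(Y(a,x)b)-Y(\sigma a,x)b-Y(a,x)\sigma b. \tag{1}$$
*Thus $H^2_{1/2}(V,V)=0$, and every graded deformation of $V$ over $\mathbb C[[\hbar]]$ is trivial.*

**Theorem B.** *$V$ has a form over a number field that contains its conformal vector. Up to isomorphism, there are only countably many rational, $C_2$-cofinite vertex operator algebras of CFT type.*

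**Method.** The starting point is Yamauchi's observation [Y] that the modular group exchanges two operations: inserting an inner automorphism in a trace, and twisting the module by Li's operator $\Delta(u,t)$ [Li1]. To first order, this twist adds $\log t\cdot Y(u_{(0)}a,t)$ to $Y(a,t)$, together with single-valued terms. The current $u$ can be recovered by applying the twisted $L(-1)$ to the vacuum.

We run this mechanism backwards, with a deformation in place of an automorphism. We insert $Y_1$ in a trace and use modularity to produce logarithmic terms (§3). A finiteness result lets us pass to the cusp and obtain a logarithmically twisted vacuum vector (§§4–6). Translating that vector produces a current whose zero mode trivializes the deformation (§7).

Han [Han] uses the non-modularity of the weight two Eisenstein series for derivations in the way we use it in §3. Traces of self-extensions appear as chiral 1-cocycles in the work of van Ekeren and Heluani [vEH]. Lemma 5 is modelled on the computation of the chiral homology of enveloping algebras in [BD], and §7 adapts Li's regular representation [Li2].

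## 2. Preliminaries

Graded vertex algebras are $\mathbb N$-graded, with grading operator $H$ and translation operator $T$. Modules are weak modules. We fix a first-order deformation $E$ and regard it as a vertex algebra over $\mathbb C$. A bar always denotes the image in $V$. Let $\lambda:V\to\mathbb C$ be the coefficient of $\mathbf 1$.

For any graded vertex algebra $W$, Zhu's operators
$$Y[a,z]=Y(e^{zH}a,e^z-1)=\sum_k a_{[k]}z^{-k-1}$$
define a second vertex algebra structure, with translation operator $T'=T+H$. The same formula makes each $W$-module a module for this structure. For $W=V$ the new algebra is isomorphic to $V$, with conformal vector $\omega-\frac{\mathbf c}{24}\mathbf 1$, where $\mathbf c$ is the central charge [Z]. We denote its weight spaces by $V_{[k]}$. Write $a[f]=\operatorname{Res}_z f(z)Y[a,z]$.

We use three published results.

**(F1)** Every $V$-module is a direct sum of simple ordinary modules [ABD]. In particular, $V$ is simple.

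**(F2)** For every $k\ge2$, the span of all $a_{(-k)}b$ has finite codimension in $V$ [GN].

**(F3)** The trace functions $\operatorname{tr}o(v)q^{L(0)-\mathbf c/24}$ of the finitely many simple modules converge on the upper half plane. Their span is stable under $SL_2(\mathbb Z)$, acting with weight $k$ for $v\in V_{[k]}$. The central charge and all conformal weights are rational [Z, DLM].

### Elliptic functions

Put $t=e^z$ and
$$P=\frac12\,\frac{t+1}{t-1}-\sum_{m\ge1}\frac{q^m}{1-q^m}(t^m-t^{-m})=\frac1z-\sum_{k\ge1}G_{2k}z^{2k-1}.$$
The $G_{2k}\in\mathbb C[[q]]$ are Eisenstein series. As a function of $t$, we have $P(t/q)=P(t)+1$.

Let $R=\mathbb C[G_4,G_6]\subset\mathbb C[[q]]$, graded by weight, with augmentation ideal $R_+$. Write $X_R=X\otimes R$. The Weierstrass function $\zeta=P+G_2z$ lies in $R((z))$.

Let $\mathcal A$ be the $R$-span of $1,\zeta',\zeta'',\dots$. This is the ring $R[\wp,\wp']$ of elliptic functions. Rescaling these elements gives an $R$-basis
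$$f_0=1,\qquad f_k\in z^k+R_+[[z]]\quad(k\le-2).$$

Let $\mathcal O=\mathbb C[t^{\pm1},(t-1)^{-1}]$. Let $\mathcal O_j$ be the subspace of functions with poles of order at most $j$ at $0$ and $\infty$. By the formula for $P$, the coefficient of $q^j$ in any $f_k$ lies in $\mathcal O_j$.

Define $\operatorname{Tr}:V_R\to\mathbb C[[q]]$ by extending $\operatorname{Tr}(v)=\operatorname{tr}_Vo(v)q^H$ linearly over $R$. For $v\in V$, the constant term of $\operatorname{Tr}(v)$ is $\lambda(v)$.

**Lemma 1.** *If $v,v'\in V_R$ and $\operatorname{Tr}(v)=G_2\operatorname{Tr}(v')$, then $\operatorname{Tr}(v')=0$.*

*Proof.* By (F3), some matrix $\left(\begin{smallmatrix}1&\ell\\0&1\end{smallmatrix}\right)$ with $\ell>0$ acts trivially on the trace functions. So does the group $\Gamma$ generated by its conjugates, which is Zariski dense in $SL_2(\mathbb C)$.

After multiplication by $q^{-\mathbf c/24}$, the hypothesis reads $\sum A_k=G_2\sum B_k$. Here the sums are finite and $A_k,B_k$ have weight $k$ for $\Gamma$. Apply an element of $\Gamma$ with bottom row $(c,d)$, and put $j=c\tau+d$. Then
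$$\sum j^kA_k(\tau)=\Big(j^2G_2(\tau)-\frac{cj}{2\pi i}\Big)\sum j^kB_k(\tau).$$
For fixed $\tau$, density makes this a polynomial identity in $c$ and $j$. The coefficient of $c$ gives $B_k(\tau)=0$ for all $k$. ∎

**Lemma 2.** *(a) If $v\in V_h$ with $h\ge2$ and $v_{(0)}=0$, then $v\in TV$.*

*(b) There is $\omega_E\in E$ lifting $\omega$ such that $(\omega_E)_{(0)}=T$.*

*Proof.* (a) Skew-symmetry gives $0=v_{(0)}\omega=T((h-1)v+Tv')$ for some $v'\in V_{h-1}$. A vector killed by $T$ is central, so it is killed by $L(0)$. Hence $(h-1)v+Tv'=0$.

(b) Let $\omega'\in E_2$ be any lift. Then $\omega'_{(0)}-T=\epsilon D$, where $D:V\to V$ has degree one and is a derivation of all the products. It kills $\mathbf 1$ and commutes with $T$.

For $v=D\omega$ we get $v_{(0)}=[D,T]=0$ and $v_{(1)}=[D,H]=-D$. By (a), $v=Tv'$, and then $D=v'_{(0)}$. Take $\omega_E=\omega'-\epsilon v'$. ∎

## 3. The trace of a deformation

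A *kernel* is a function $g(z,w)$ of the form $f(z)h(w)$ or $f(w)K(z,w)$, where $f,h\in\mathcal A$ and
$$K(z,w)=\zeta(z-w)-\zeta(z)+\zeta(w)=P(z-w)-P(z)+P(w).$$
A kernel is elliptic in each variable. Write its Laurent expansions at $z=w$, at $w=0$ and at $z=0$ as
$$\sum_k g^0_k(w)(z-w)^k,\qquad\sum_k g^1_k(z)w^k,\qquad\sum_k g^2_k(w)z^k.$$
All the coefficients $g^i_k$ lie in $\mathcal A$. For $g=f(w)K$, the first expansion begins with $g^0_{-1}=f$.

For $W=E$ or $V$, let $J(W)$ be the quotient of the $R$-module $W\otimes\mathcal A\otimes V$ by the relations below. We write $[a,f\,|\,n]$ for the class of $a\otimes f\otimes n$, and $g$ runs over all kernels.
$$[\mathbf 1,f\,|\,n]=0,\qquad [T'a,f\,|\,n]=-[a,f'\,|\,n],\tag{2}$$
$$\sum_k[a_{[k]}b,g^0_k\,|\,n]=\sum_k[a,g^1_k\,|\,\bar b_{[k]}n]-\sum_k[b,g^2_k\,|\,\bar a_{[k]}n].\tag{3}$$
The sums are finite. This is a version of chiral 1-chains modulo boundaries. By the Jacobi identity, $[a,f\,|\,n]\mapsto a[f]n$ defines a map $\partial:J(V)\to V_R$.

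Let $J_\epsilon\subset J(E)$ be the span of the symbols $[\epsilon v,f\,|\,n]$. Then $J(E)/J_\epsilon=J(V)$.

### Trace identities

We take traces on $V$ over $\mathbb C$ and on $E$ over $\mathbb C[\epsilon]/(\epsilon^2)$. An *operator series* is a series $X(t)=\sum X_mt^{-m}$, where $X_m$ has degree $-m$ and is linear over the relevant ring. An example is $a(t)=Y(t^Ha,t)$, which we denote simply by $a$.

Attach variables $t_0,t_1,t_2$ to three operator series $X^0,X^1,X^2$. Regard a kernel as a function of these variables through $e^z=t_1/t_0$ and $e^w=t_2/t_0$. For any ordering $(i,j,l)$, the trace
$$\operatorname{tr}X^i(t_i)X^j(t_j)X^l(t_l)q^H$$
is a formal power series in $t_j/t_i$, $t_l/t_j$ and $qt_i/t_l$. So is the expansion of $g$ in the region $|t_i|>|t_j|>|t_l|>|qt_i|$. Indeed, $g$ is a polynomial over $\mathbb C[[q]]$ in $P$ and its derivatives, evaluated at ratios of the variables.

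Let $\langle X^iX^jX^l\rangle_g$ be the constant term in $t_0,t_1,t_2$ of the product of these two series. It is a power series in $q$, and each of its coefficients is a finite sum. Define brackets $\langle\,\cdot\ \cdot\,\rangle_h$ of two operator series in the same way, for $h\in\mathcal A+P\mathcal A$.

**Lemma 3.** *(a) For a kernel $g$ and for $f\in\mathcal A$, the brackets $\langle\cdots\rangle_g$ and $\langle\cdots\rangle_f$ are cyclically invariant.*

*(b) Let vectors $a,b$ be placed at $t_i,t_j$, and let $X$ be any operator series placed at the remaining variable. If $g=\sum g_kx^k$ at $t_i=e^xt_j$, then*
$$\langle X\,a\,b\rangle_g-\langle X\,b\,a\rangle_g=\sum_k\langle X\ a_{[k]}b\rangle_{g_k}.$$

*(c) For $n,v\in V$ placed at $t_0,t_1$, and $f\in\mathcal A$, we have $\langle n\,v\rangle_f=\operatorname{Tr}(v[Pf]n)$.*

*Proof.* (a) Use cyclicity of the trace, the identity $q^HX(t)=X(qt)q^H$, and invariance of the function under each substitution $t_i\mapsto qt_i$.

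(b) For $h\in\mathcal O$, the Jacobi identity says
$$\operatorname{CT}_s\big(\iota_\infty h(s)\,a(st)b(t)-\iota_0h(s)\,b(t)a(st)\big)=\big(\operatorname{Res}_xh(e^x)Y[a,x]b\big)(t).\tag{4}$$
Here $\operatorname{CT}$ is the constant term, and $\iota_\infty,\iota_0$ are the expansions at $s=\infty$ and $s=0$.

Put $t_i=st_j$, and let $t_l$ be the remaining variable. Expand $g$ as a power series in $t_j/t_l$ and $qt_l/t_j$. Its coefficients, as functions of $s$, lie in $\mathcal O$. Expanding them at $s=\infty$, $0$ and $1$ gives the three expansions of $g$ that occur in the statement. Now apply (4) to each coefficient.

(c) Apply (4) to the $q$-coefficients of $h=Pf$. This gives $\operatorname{Tr}(v[h]n)=\langle v\,n\rangle_h-\langle n\,v\rangle_h$. Moving $v$ around the trace turns the first term into $\langle n\,v\rangle_{h(t/q)}$. Finally, $h(t/q)=h(t)+f(t)$. ∎

**Proposition 4.** *There is an $R$-linear map $\phi_1:J_\epsilon\to\mathbb C[[q]]$ with*
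$$\phi_1[\epsilon v,f\,|\,n]=\operatorname{Tr}(v[zf]n).$$

*Proof.* For $a\in E$, write its operator series on $E$ as $\bar a(t)+\epsilon\dot a(t)$, where $\dot a(t)$ is an operator series on $V$. Define
$$\phi_0[a,f\,|\,n]=\langle n\,\dot a\rangle_f.$$
This respects (2), because $\dot{\mathbf 1}=0$ and $(T'a)(t)=t\partial_ta(t)$.

To check (3), place $n,a,b$ at $t_0,t_1,t_2$. Apply Lemma 3(b) on $E$, taking for $X$ the $\epsilon$-linear extension of the undeformed series $n(t_0)$. The coefficient of $\epsilon$ gives
$$\sum_k\phi_0[a_{[k]}b,g^0_k\,|\,n]=\big(\langle n\dot a\bar b\rangle_g-\langle n\bar b\dot a\rangle_g\big)+\big(\langle n\bar a\dot b\rangle_g-\langle n\dot b\bar a\rangle_g\big).$$
By Lemma 3(a), the right side equals
$$\big(\langle\dot a\bar bn\rangle_g-\langle\dot an\bar b\rangle_g\big)-\big(\langle\dot b\bar an\rangle_g-\langle\dot bn\bar a\rangle_g\big).$$
By Lemma 3(b) on $V$, followed by (a), this is $\phi_0$ of the right side of (3). So $\phi_0$ is defined on $J(E)$.

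By Lemma 3(c),
$$\phi_0[\epsilon v,f\,|\,n]=\operatorname{Tr}(v[\zeta f]n)-G_2\operatorname{Tr}(v[zf]n).$$
Suppose $\sum_i[\epsilon v_i,h_i\,|\,n_i]=0$ in $J(E)$. Applying $\phi_0$ and Lemma 1 gives $\sum_i\operatorname{Tr}(v_i[zh_i]n_i)=0$. Hence $\phi_1$ is well defined. ∎

The factor $z=\log t$ in $\phi_1$ is the source of the logarithmic twist.

## 4. A free cover

We next realize maps out of $J(E)$ as functionals on a module. The relation $T(\epsilon\mathbf 1)=0$ obstructs this for $E$ itself, so we first remove the $T$-torsion.

Give $\mathbb C[e_0,e_1,\dots]$ the commutative vertex algebra structure with $Te_i=e_{i+1}$ and $\operatorname{wt}e_i=i$. Let $\mathfrak m$ be the ideal generated by all the $e_i$, and put $\mathfrak L=E\otimes\mathfrak m$. This is an ideal in a tensor product of vertex algebras, so it is a graded Lie conformal algebra. The substitution $e_0\mapsto1$, $e_i\mapsto0$ for $i>0$, gives a graded surjection $\mathfrak L\to E$.

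The operator $T$ is injective on $\mathfrak m$. It is therefore injective on $\mathfrak L$, as one sees from the component of highest $\mathfrak m$-weight. Being graded and torsion-free, $\mathfrak L$ has a homogeneous $\mathbb C[T]$-basis $B$. Its mode Lie algebra $\widehat{\mathfrak L}$ has basis $b_{(k)}$, with $b\in B$ and $k\in\mathbb Z$.

Let $F$ be the enveloping vertex algebra of $\mathfrak L$. Its modules are the $\widehat{\mathfrak L}$-modules in which $a_{(k)}m=0$ for $k\gg0$, for each $a$ and $m$ [Pr]. We obtain a graded surjection $\pi:F\to E$.

Put $I=\ker(F\to V)$, and define $\delta:I\to V$ by $\pi y=\epsilon\,\delta y$. The map $\delta$ is $F$-linear and commutes with $T$ and $H$.

Let $\mathfrak p\subset\widehat{\mathfrak L}$ be the subalgebra of modes of degree at most $-2$. It is spanned by the $b_{(k)}$ with $k>\operatorname{wt}b$. Induce its trivial module:
$$M=U(\widehat{\mathfrak L}\rtimes\mathbb CT)\otimes_{U(\mathfrak p)}\mathbb C.$$
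This is an $F$-module with a compatible operator $T$. Sending the generator to $\mathbf 1$ gives a surjection $M\to V$ that commutes with $F$ and $T$. Let $\Omega$ be its kernel. The modes of elements of $I$ map $M$ into $\Omega$.

**Lemma 5.** *For any $R$-module $\Lambda$ and any $R$-linear map $\phi:J(E)\to\Lambda$, there is an $R$-linear map $\chi:M_R\to\Lambda$ such that*
$$\chi(a[f]m)=\phi[\pi a,f\,|\,\bar m]\qquad(a\in F,\ f\in\mathcal A,\ m\in M).\tag{5}$$

*Proof.* The products $a_{[k]}b$ with $k\ge0$ make
$$\mathfrak o=(\mathfrak L\otimes\mathcal A)/\operatorname{im}(T'+\partial_z)$$
a Lie algebra over $R$. It acts on $M_R$ by the operators $a[f]$. It is spanned by the $b\otimes f_k$ with $b\in B$.

For the PBW filtration, $\operatorname{gr}M=\operatorname{Sym}S$. Here $S$ has a basis consisting of $T$ and the $b_{(k)}$ with $k\le\operatorname{wt}b$. The operator $b[f_k]$ acts on $\operatorname{gr}M_R$ as multiplication by an element
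$$b_{(k)}+\sum_{k<j\le\operatorname{wt}b}r_jb_{(j)},\qquad r_j\in R.$$
By triangularity, these elements form part of an $R$-basis of $S_R$. Hence $\mathfrak o$ is $R$-free and $M_R$ is free over $U_R(\mathfrak o)$.

By (2), and by (3) for product kernels, the formula
$$(a\otimes f)(n,c)=\big(\bar a[f]n,\ \phi[\pi a,f\,|\,n]\big)$$
defines an action of $\mathfrak o$ on $V_R\oplus\Lambda$. By freeness, $M_R\to V_R$ lifts to an $\mathfrak o$-map $m\mapsto(\bar m,\chi(m))$. This proves (5) for $a\in\mathfrak L$.

Let $F^i$ be the PBW filtration of $F$. For $a\in\mathfrak L$ and $k\ge0$ we have $a_{[k]}F^i\subset F^i$. Also $F^{i+1}=F^i+\mathfrak L_{[-1]}F^i$. Both sides of (5) vanish on $F^0=\mathbb C\mathbf 1$.

Assume (5) on $F^i$. Take $a\in\mathfrak L$, $b\in F^i$ and $g=f(w)K$. The Jacobi identity on $M$ gives
$$\sum_k(a_{[k]}b)[g^0_k]m=\sum_ka[g^1_k]b_{[k]}m-\sum_kb[g^2_k]a_{[k]}m.$$
Apply $\chi$, and compare with $\phi$ applied to (3). All corresponding terms agree by induction, except possibly the term $k=-1$ on the left. So that term agrees too, which is (5) for $a_{[-1]}b$. ∎

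## 5. Finiteness

**Proposition 6.** *$J(V)$ is the direct sum of a finitely generated $R$-module and a free $R$-module.*

*Proof.* In this proof, all modes and weights refer to the square-bracket structure.

Put $\bar J=J(V)/R_+J(V)$, and write $[a,k\,|\,n]$ for the class of $[a,f_k\,|\,n]$. Give this symbol degree $\operatorname{wt}a+\operatorname{wt}n-k-1$. Then $J(V)$ is graded, is bounded below, and has finite-dimensional graded pieces. The map $\partial$ induces
$$\bar\partial:\bar J\to V,\qquad[a,k\,|\,n]\mapsto a_{[k]}n.$$
By $C_2$-cofiniteness, $\bar\partial$ is surjective in large degree. We show that it is also injective in large degree.

*Step 1: an operator identity.* Let $\mathcal U\subset\operatorname{End}M$ be the algebra generated by the modes of $F$. Let $\mathcal I$ be the two-sided ideal generated by the modes of $I$. Repeated use of the commutator formula gives the following statement.

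$(*)$ For each $u\in\mathcal U$ there is $l$ such that, for all $a\in F$ and $k\in\mathbb Z$, the operator $ua_{[k]}$ is a finite sum of terms $a'_{[k']}u'$ with $k'\le k+l$. If $u\in\mathcal I$, each term can be taken with $a'\in I$ or $u'\in\mathcal I$.

Let $C\subset\Omega$ be the span of all $a_{[k]}m$ with $a\in F$, $k\le-2$ and $m\in\Omega$. Let $\mathrm{pr}:\Omega\to\Omega/C$ be the projection. Consider the right $\mathcal U$-module
$$Q=\mathrm{pr}\circ\mathcal U\subset\operatorname{Hom}(\Omega,\Omega/C).$$
By $(*)$, each element of $Q$ is killed by all $a_{[k]}$ with $k\ll0$. The Borcherds identity on $\Omega$ therefore holds on $Q$, with finite sums.

Thus $Q/(\mathrm{pr}\circ\mathcal I)$ is a right $V$-module. The contragredient formula [FHL, §5.2] turns it into a left $V$-module with the same operator $L[0]$. By (F1), this operator is locally finite.

Choose $\nu\in F$ lifting $\omega-\frac{\mathbf c}{24}\mathbf 1$, and put $L_0=\nu_{[1]}$. We obtain a nonzero polynomial $p$ and an element $\eta\in\mathcal I$ such that
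$$(p(L_0)-\eta)\,\Omega\subset C.\tag{6}$$
Fix $k_0\ge2+\max(l,\deg p)$, where $l$ is given by $(*)$ for $\eta$.

*Step 2: symbols with high poles.* Let $\phi$ be a linear functional on $\bar J_d$. Extend it by zero to $\bar J$, and regard it as a map $J(E)\to R/R_+=\mathbb C$. Lemma 5 gives $\chi\in M^*$ with
$$\chi(a_{[k]}m)=\phi[\bar a,k\,|\,\bar m]\qquad(k\le-2).$$
In particular $\chi(C)=0$. By (6), $\chi\circ(p(L_0)-\eta)$ descends to a functional $\psi$ on $V$.

By $(*)$, we have $\chi(\eta a_{[k]}m)=0$ for $k\le-k_0$. We also claim that
$$\chi(L_0^ja_{[k]}m)=d^j\phi[\bar a,k\,|\,\bar m]\qquad(k\le-2-j).$$
This follows by induction on $j$ from
$$L_0a_{[k]}=(\nu_{[0]}a)_{[k+1]}+(\nu_{[1]}a)_{[k]}+a_{[k]}L_0.$$
Indeed, by (2), the three terms multiply a homogeneous symbol by $-k-1$, $\operatorname{wt}\bar a$ and $\operatorname{wt}\bar m$. These add up to its degree.

Consequently, the functional $\phi'=p(d)\phi-\psi\bar\partial$ on $\bar J_d$ kills every symbol $[a,k\,|\,n]$ with $k\le-k_0$. The bound $k_0$ does not depend on $d$ or $\phi$.

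*Step 3: the remaining symbols.* For product kernels, (3) reduces to
$$\sum_{i\ge0}\binom ki[a_{[i]}b,k+k'-i\,|\,n]=[a,k\,|\,b_{[k']}n]-[b,k'\,|\,a_{[k]}n].$$
Taking $k'=-k_0$ shows that $\phi'$ kills every symbol $[a,k\,|\,b_{[-k_0]}n]$. By (F2), there is $j_0$, independent of $d$, such that $\phi'$ kills all symbols with $\operatorname{wt}n>j_0$.

For $g=f(w)K$, relation (3) expresses $[a_{[-1]}b,f\,|\,n]$ through symbols with first entry $a$, $b$ or $a_{[i]}b$, where $i\ge0$. If $a$ and $b$ have positive weight, all these entries have smaller weight than $a_{[-1]}b$. Relation (2) similarly reduces a first entry $T'a$.

By $C_2$-cofiniteness, there is $j_1$ such that every vector of weight greater than $j_1$ is a sum of vectors of these two forms. Hence $\bar J$ is spanned by symbols with $\operatorname{wt}a\le j_1$.

It follows that $\phi'=0$ when $d>j_0+j_1+k_0$. If also $p(d)\ne0$, every functional on $\bar J_d$ factors through $\bar\partial$. So $\bar\partial$ is injective in degree $d$.

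*Step 4: conclusion.* Choose $d_0$ such that $\bar\partial$ is bijective in all degrees greater than $d_0$. By the graded Nakayama lemma, the composite
$$J(V)\to V_R\to\bigoplus_{d>d_0}V_{[d]}\otimes R$$
is surjective. Its target is free, so it splits. Its kernel reduces modulo $R_+$ to the finite-dimensional space $\bigoplus_{d\le d_0}\bar J_d$, and is therefore finitely generated. ∎

## 6. Passing to the cusp

Regard $\mathcal O$ as a subring of $\mathbb C((t-1))$, and $\log t$ as an element of $\mathbb C[[t-1]]$.

For an $F$-module $X$, let $\mathcal D(X)$ consist of the functionals $\alpha\in X^*$ with the following property. For each $a\in F$ there is $k$ such that
$$\alpha(Y(a,t-1)m)\in\mathcal O_k\qquad\text{for all }m\in X.\tag{7}$$

Let $\mathcal G$ consist of the pairs $(\alpha,\beta)\in\mathcal D(\Omega)\oplus\mathcal D(V)$ with the following property. For each $y\in I$ there is $k$ such that
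$$\alpha(Y(y,t-1)m)-\log t\cdot\beta(Y(\delta y,t-1)\bar m)\in\mathcal O_k\qquad\text{for all }m\in M.\tag{8}$$

For homogeneous $a,n\in V$, the series $\lambda(Y(a,t-1)n)$ is a multiple of $(t-1)^{-\operatorname{wt}a-\operatorname{wt}n}$. So $\lambda\in\mathcal D(V)$, and these functions are regular at $t=0$.

**Proposition 7.** *There is $\alpha$ with $(\alpha,\lambda)\in\mathcal G$.*

*Proof.* By Proposition 6, we can write $J(E)=J'\oplus J''$, where $J''$ is free, $J_\epsilon\subset J'$, and $J'/J_\epsilon$ is finitely generated.

The field $\mathbb C((q))$ contains $R$, so it is an injective $R$-module. Extend $\phi_1$ to a map $J'\to\mathbb C((q))$, and then by zero on $J''$. By finite generation, the resulting map $\phi$ takes values in $\Lambda=q^{-r}\mathbb C[[q]]$ for some $r\ge0$. Let $\chi:M_R\to\Lambda$ be given by Lemma 5.

Let $h(z)\in\Lambda((z))$ be either of the series
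$$\chi(Y[a,z]m)\qquad(a\in F,\ m\in\Omega),$$
$$\chi(Y[y,z]m)-z\operatorname{Tr}(Y[\delta y,z]\bar m)\qquad(y\in I,\ m\in M).$$
By (5) and Proposition 4, $\operatorname{Res}_zfh=0$ for every $f\in\mathcal A$.

This forces $h$ to be a finite sum $\sum c_kf_k$ with $c_k\in\Lambda$. Indeed, taking $f=1$ shows that $h$ has no residue. So we can subtract such a sum to leave a series in $z\Lambda[[z]]$. This remainder is still orthogonal to $\mathcal A$, and pairing it successively with $f_{-2},f_{-3},\dots$ shows that it vanishes.

The coefficient of $q^0$ in $h$ therefore lies in $\mathcal O_r$. For $m\in\Omega$, let $\alpha(m)$ be the coefficient of $q^0$ in $\chi(m)$. Since $Y[a,z]=t^{\operatorname{wt}a}Y(a,t-1)$ for homogeneous $a$, conditions (7) and (8) hold for $(\alpha,\lambda)$. ∎

## 7. Recovering the current

For $\alpha\in\mathcal D(X)$, define $Y^0(a,t)\alpha\in X^*((t))$ by expanding the rational functions (7) at $t=0$. For $\xi\in\mathcal G$ and $y\in I$, define $\Theta(y,t)\xi\in M^*((t))$ by expanding the rational functions (8) at $t=0$.

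**Lemma 8.** *The operators $Y^0$ make $\mathcal D(X)$ an $F$-module, and $\mathcal G$ is a submodule of $\mathcal D(\Omega)\oplus\mathcal D(V)$. The coefficients of $\Theta(y,t)$ map $\mathcal G$ into $\mathcal D(M)$, and*
$$[a_{(0)},\Theta(y,t)]=\Theta(a_{(0)}y,t)\qquad(a\in F).$$

*Proof.* Put $x_i=t_i-1$. We treat two cases together. In the first, take $\alpha\in\mathcal D(X)$, $a,b\in F$ and $m\in X$, and set
$$A=\alpha(Y(a,x_1)Y(b,x_2)m),\qquad A'=\alpha(Y(b,x_2)Y(a,x_1)m).$$
In the second, take $\xi=(\alpha,\beta)\in\mathcal G$, $a\in F$, $b\in I$ and $m\in M$. Subtract from each of $A,A'$ the product of $\log t_2$ with the corresponding expression in $\beta,\bar a,\delta b,\bar m$.

In both cases there are $k$ and $N$, independent of $m$, such that:

- the $x_2$-coefficients of $A$ lie in $\mathcal O_k$ as functions of $t_1$;
- the $x_1$-coefficients of $A'$ lie in $\mathcal O_k$ as functions of $t_2$;
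- $(t_1-t_2)^NA=(t_1-t_2)^NA'$.

The common series in the last line has bounded pole order in both $x_1$ and $x_2$. The elements of $\mathcal O_{k+N}$ with a bounded pole at $1$ form a finite-dimensional space. So this series lies in $\mathcal O_{k+N}\otimes\mathcal O_{k+N}$.

Thus $A$ and $A'$ are the expansions at $t_2=1$ and at $t_1=1$ of a single rational function
$$\Psi\in(t_1-t_2)^{-N}\,\mathcal O_{k+N}\otimes\mathcal O_{k+N}.$$
By associativity, the expansion of $\Psi$ at $t_1=t_2$ is (7), respectively (8), for the vector $Y(a,t_1-t_2)b$ at $t=t_2$. In the second case this uses the $F$-linearity of $\delta$.

Now expand $\Psi$ at $t_2=0$. Each coefficient lies in some $\mathcal O_{k'}$, with $k'$ independent of $m$. This expansion commutes with expansion at $t_1=1$. Hence the coefficients of $Y^0(b,t_2)\alpha$ lie in $\mathcal D(X)$ in the first case, and those of $\Theta(b,t_2)\xi$ lie in $\mathcal D(M)$ in the second. Expanding instead at $t_1=0$ shows that $Y^0(a,t_1)$ preserves $\mathcal G$.

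The two products of the new operators and their iterate, evaluated on $m$, are therefore the three standard expansions of $\Psi$ near $t_1=t_2=0$. This is the Jacobi identity, for $Y^0$ in the first case and between $Y^0$ and $\Theta$ in the second. The commutator formula follows, and clearly $Y^0(\mathbf 1,t)=\mathrm{id}$. ∎

Restriction to $\Omega$ gives a module map
$$\varrho:\mathcal D(M)\to\mathcal G,\qquad u\mapsto(u|_\Omega,0),$$
whose kernel is $\mathcal D(V)$. For $y\in I$, the definitions give
$$\varrho\,\Theta(y,t)=Y^0(y,t)\ \text{ on }\mathcal G,\qquad\Theta(y,t)\,\varrho=Y^0(y,t)\ \text{ on }\mathcal D(M).\tag{9}$$
In particular, $I$ acts as zero on $\ker\varrho$ and on $\operatorname{coker}\varrho$. Both are therefore $V$-modules.

Differentiating (8) gives, for $\xi=(\alpha,\beta)$,
$$\Theta(Ty,t)\xi=\partial_t\Theta(y,t)\xi+t^{-1}Y^0(\delta y,t)\beta.\tag{10}$$

### A translation operator

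Choose $\tilde\omega\in F$ with $\pi\tilde\omega=\omega_E$, and put $\theta=T-\tilde\omega_{(0)}$ on $F$ and on $M$. By Lemma 2(b), we have $\pi\theta=0$ on $F$ and $\theta M\subset\Omega$. Moreover,
$$\theta Y(a,x)m=Y(a,x)\theta m+Y(\theta a,x)m.\tag{11}$$
By (11), the transpose $\theta^*$ preserves $\mathcal D(M)$ and $\mathcal D(\Omega)$. It is zero on $\mathcal D(V)$.

Let $(\alpha,\beta)\in\mathcal G$. The functional $\alpha\theta$ is defined on all of $M$. It lies in $\mathcal D(M)$ by (7), (8) and (11), because $\delta\theta a=0$. Hence $\theta^*\mathcal G\subset\operatorname{im}\varrho$.

Equation (11) also gives $[\theta^*,Y^0(a,t)]=-Y^0(\theta a,t)$ and $[\theta^*,\Theta(y,t)]=-\Theta(\theta y,t)$. Put $L=\tilde\omega_{(0)}-\theta^*$ on $\mathcal D(M)$ and on $\mathcal G$. Then
$$[L,Y^0(a,t)]=Y^0(Ta,t)=\partial_tY^0(a,t),\qquad[L,\Theta(y,t)]=\Theta(Ty,t).\tag{12}$$
The operator $L$ commutes with $\varrho$. It induces $L(-1)$ on $\ker\varrho$ and on $\operatorname{coker}\varrho$.

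### Proof of Theorem A

The series $Y^0(v,t)\lambda$ has no pole at $t=0$. So $L(-1)\lambda=0$, and
$$j:V\to\mathcal D(V),\qquad j(v)=Y^0(v,t)\lambda\big|_{t=0}$$
is a module map [LL, §4.7]. It is injective because $V$ is simple. By (F1), it has a $V$-linear left inverse $\kappa$.

By Proposition 7, the image of the module map $\operatorname{coker}\varrho\to\mathcal D(V)$, $(\alpha,\beta)\mapsto\beta$, contains $\lambda$. By (F1), this map has a $V$-linear section over its image. Hence $\lambda$ has a preimage killed by $L(-1)$. In other words, there are $\xi=(\alpha,\lambda)\in\mathcal G$ and $u\in\mathcal D(M)$ with
$$L\xi=\varrho(u).$$
The vector $u$ is the required current.

By (12), $F\oplus\mathcal D(M)$ is a vertex algebra in which $\mathcal D(M)$ is a square-zero ideal and $Y(u,t)a=e^{tL}Y^0(a,-t)u$ [LL, §4.8]. Zero modes are derivations, so we obtain a derivation
$$D:F\to\mathcal D(M),\qquad Da=u_{(0)}a=-\operatorname{Res}_te^{-tL}Y^0(a,t)u.$$

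For every $a\in F$, equation (12) gives
$$\varrho(Da)=-\operatorname{Res}_te^{-tL}Y^0(a,t)L\xi=\operatorname{Res}_t\partial_t\big(e^{-tL}Y^0(a,t)\xi\big)=0.$$
Thus $D$ takes values in $\mathcal D(V)$.

For $y\in I$, equations (9), (10) and (12) give
$$\begin{aligned}
Dy&=-\operatorname{Res}_te^{-tL}\Theta(y,t)L\xi\\
&=\operatorname{Res}_t\partial_t\big(e^{-tL}\Theta(y,t)\xi\big)+\operatorname{Res}_tt^{-1}e^{-tL}Y^0(\delta y,t)\lambda\\
&=j(\delta y).
\end{aligned}$$

Since $\kappa$ commutes with all modes, including $L(-1)$, the map $\kappa D:F\to V$ is a derivation. It agrees with $\delta$ on $I$. Therefore
$$\pi-\epsilon\kappa D:F\to E$$
is a vertex algebra homomorphism that kills $I$. It descends to a homomorphism $V\to E$ of the form $a\mapsto a+\epsilon\sigma a$.

The homomorphism property says that $\sigma\mathbf 1=0$ and that (1) holds. Both $Y$ and $Y_1$ respect the grading, so the weight-preserving component of $\sigma$ also satisfies these equations.

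Finally, let $Y+\hbar^kY_k+\cdots$ be a graded formal deformation. Then $Y+\epsilon Y_k$ is a first-order deformation, and conjugating by $1+\hbar^k\sigma$ removes the term of order $k$. The successive conjugations converge $\hbar$-adically on each weight space. ∎

## 8. Proof of Theorem B

*Descent to $\overline{\mathbb Q}$.* Fix a homogeneous basis of $V$ containing $\mathbf 1$. Let $x_n$ be the finite list of structure constants of the products whose inputs and output have weight at most $n$. The group $\mathbf G_n=\prod_{i=1}^nGL(V_i)$ acts on the affine space of such lists. Let $O_n$ be the orbit of $x_n$.

Let $d$ be a derivation of the field $\mathbb C$. The vertex algebra axioms are polynomial identities with integer coefficients. So applying $c\mapsto c+\epsilon\,dc$ to all structure constants gives a first-order deformation. By Theorem A, $dx_n$ is tangent to $O_n$.

Let $Z$ be the smallest closed subvariety defined over $\overline{\mathbb Q}$ that contains $x_n$. Then $x_n$ is a generic point of $Z$, and the vectors $dx_n$ span $T_{x_n}Z$. Choose $g\in\mathbf G_n$ generic over $\overline{\mathbb Q}(x_n)$. At the generic point $(g,x_n)$, the action map on $\mathbf G_n\times Z$ has rank $\dim O_n$.

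Hence $O_n$ is open and dense in $\overline{\mathbf G_nZ}$, which is defined over $\overline{\mathbb Q}$. So $O_n$ contains a $\overline{\mathbb Q}$-point and is itself defined over $\overline{\mathbb Q}$.

The truncation maps $O_{n+1}\to O_n$ are surjective. We can therefore choose compatible points $y_n\in O_n(\overline{\mathbb Q})$. The sets $\{g\in\mathbf G_n:gx_n=y_n\}$ form an inverse system of nonempty cosets of algebraic groups. Their images at each fixed level are closed and decreasing, so they stabilize. The inverse limit is thus nonempty. This gives a homogeneous basis of $V$ with algebraic structure constants.

*Descent to a number field.* By $C_2$-cofiniteness, finitely many of these basis vectors $a^1,\dots,a^s$, all of positive weight, strongly generate $V$. Call
$$a^{i_1}_{(k_1)}\cdots a^{i_l}_{(k_l)}\mathbf 1$$
a *creation monomial* if every $k_j$ is negative. Express each of the finitely many nonzero products $a^i_{(k)}a^j$ with $k\ge0$ as a $\overline{\mathbb Q}$-linear combination of creation monomials. The coefficients generate a number field $\Bbbk$.

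Every monomial can now be rewritten as a $\Bbbk$-linear combination of creation monomials. To see this, induct on $\sum_j\operatorname{wt}a^{i_j}$ and move the nonnegative modes to the right. The commutator and iterate formulas express each correction through monomials with a smaller sum. This procedure depends only on the weights of the generators and the chosen expressions.

Thus the $\Bbbk$-span $V_\Bbbk$ of the monomials is closed under all products, and $\lambda(V_\Bbbk)\subset\Bbbk$.

Since $V$ is simple, a vector $v$ vanishes exactly when $\lambda(uv)=0$ for every product $u$ of modes of the generators. So the linear relations among monomials are the solutions of a linear system over $\Bbbk$, and this system is determined by our finite data. It follows that $V=V_\Bbbk\otimes_\Bbbk\mathbb C$, and that the data determine $V$ as a graded vertex algebra. There are only countably many possible data.

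*The conformal vector.* It remains to show that $\omega$ is the only $v\in V_2$ with $v_{(0)}=T$ and $v_{(1)}=H$. These are linear equations over $\Bbbk$. Uniqueness will therefore show both that $\omega\in V_\Bbbk$ and that the graded vertex algebra determines $\omega$.

By Lemma 2(a), the difference of two solutions is $Tu$, where $u\in V_1$ and $u_{(0)}=0$. We show that $u=0$; see also [Han]. Lemma 3(c) with $f=1$ gives $\operatorname{Tr}(u[P]n)=0$ for all $n\in V$. By Lemma 1, $\operatorname{Tr}(u_{[1]}n)=0$, so $\lambda(u_{[1]}n)=0$.

Now $u_{[1]}=\sum_{m\ge1}\frac{(-1)^{m-1}}{m}u_{(m)}$. Taking $n$ homogeneous shows that $\lambda(Y(u,x)n)=0$ for all $n$. By skew-symmetry, $\lambda$ vanishes on the ideal generated by $u$. Simplicity gives $u=0$. ∎
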